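\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\QSt}{QSt}

\title[The Arnold conjecture for periodic points]
{The Arnold conjecture for periodic points\\ on products of spheres and on quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the ring isomorphism between Floer and quantum cohomology, and its
$\Z/2$-equivariant version, to prove that a Hamiltonian diffeomorphism of a product
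of $n$ two-spheres with commensurable areas, or of the $n$-dimensional quadric, has
at least $n+1$ fixed points or infinitely many periodic points. No nondegeneracy is
assumed. Thus Arnold's bound, now known to fail for fixed points in both families,
holds there for periodic points. We also prove that on any product of two-spheres
a Hamiltonian diffeomorphism with finitely many periodic points is recurrent in the
spectral norm.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

Floer homology was built to count fixed points of Hamiltonian diffeomorphisms. Its
identification with quantum homology, made explicit by Piunikhin, Salamon and Schwarz
\cite{PSS} and carried to all closed symplectic manifolds by Lu \cite{Lu}, bounds the
number of nondegenerate fixed points by the sum of the Betti numbers. The ring
structure was expected to do the same for degenerate ones. Since $[\omega]^n\ne0$,
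Arnold's conjecture predicts at least $n+1$ fixed points on a closed symplectic
manifold $(M,\omega)$ of dimension $2n$. This is true for $\CP^n$ \cite{Fo}, and the
quantum product gives weaker bounds elsewhere \cite{Sch}.

In 2026 the prediction turned out to be false. There are Hamiltonian diffeomorphisms
with two fixed points on $S^2\times S^2$ \cite{J} and with three on the quadric
threefold \cite{O}; see \cite{BK} for flag manifolds. Jiao and Yuan \cite{JY} found
examples with a single fixed point, for instance on the product of $n\ge3$ spheres of
areas $1,\dots,1,1+1/l$ with $l$ large.

One may then ask whether Arnold's bound holds for \emph{periodic} points. It does on
the manifolds covered by the Conley conjecture \cite{GG4}, where there are always
infinitely many. The difficulty lies with manifolds, such as those just listed, that
carry Hamiltonian diffeomorphisms with finitely many periodic points. For such maps
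the theorems of Hofer--Zehnder type \cite{Sh1,AL,BX1} determine the total dimension of
the local Floer cohomology. They do not bound the number of points from below, because
one degenerate point may have local cohomology of large dimension.

The purpose of this paper is to answer the question for products of spheres with
commensurable areas and for quadrics. For products of spheres the answer comes from a
rigidity theorem: a map with finitely many periodic points has iterates that tend to
the identity in the spectral norm. Ginzburg and G\"urel \cite{GG3} proved this for
pseudo-rotations of $\CP^n$ by an index argument, which uses that the minimal Chern
number is $n+1$. A product of $n$ spheres has minimal Chern number $2$ for every $n$,
and another mechanism is needed.

Our mechanism uses the quantum Steenrod square. Comparing $\phi$ with $\phi^2$ through
the Steenrod square of the point class is an idea of Shelukhin \cite{Sh2} and of
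\c{C}ineli, Ginzburg and G\"urel \cite{CGG}, extended in \cite{BSWX}. They use it to
exclude pseudo-rotations when that square is undeformed. On a product of spheres it is
deformed, and we apply the idea to a different class. Step 1 in \S4.1 follows
Shelukhin's proof in \cite{Sh1}, with a generic twist of the coefficients in the
spirit of \cite{BX1}.

\subsection{Outline and the main result}

Call $\psi\in\Ham(M,\omega)$ \emph{settled} if it has finitely many periodic points,
all of them are fixed, and no eigenvalue of $d\psi$ at a fixed point is a root of
unity other than $1$. Every Hamiltonian diffeomorphism with finitely many periodic
points has a settled iterate. For a settled $\psi$ and $k\ge1$ put
\begin{equation}\label{delta}
\delta_k=\max_\theta\ \operatorname{dist}(k\theta,\Z),
\end{equation}
where $e^{2\pi i\theta}$ runs over the eigenvalues of modulus one at all fixed points,
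and $\max\emptyset=0$. By Dirichlet's theorem $\liminf_k\delta_k=0$. Write $S^2(a)$
for the sphere of area $a$, and $\gamma$ for the spectral norm with coefficients in
$\F_2$.

In characteristic two, the square of every quantum cohomology class of a product of
spheres is a multiple of the unit. Dually, there is a class whose quantum Steenrod
square is a multiple of the point class. We shall see that these two facts force, for
every $k$, some fixed point of $\psi^k$ to carry a local Floer class with nonzero
square. A local analysis shows that when $\delta_k$ is small such a class can be
squared many more times without vanishing. Along these squarings the spectral norm
doubles exactly. Since it is bounded, it must have been small to begin with. A
Lusternik--Schnirelmann argument then counts the fixed points. Our main results are:

\begin{thm}\label{main}
Let $(M^{2n},\omega)$ be one of the following manifolds:
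\begin{enumerate}
\item[(a)] $S^2(a_1)\times\dots\times S^2(a_n)$ with all $a_i/a_j$ rational;
\item[(b)] $S^2(a_1)\times S^2(a_2)$ with arbitrary areas;
\item[(c)] the smooth quadric in $\CP^{n+1}$, $n\ge2$, with the Fubini--Study form.
\end{enumerate}
If $\phi\in\Ham(M,\omega)$ has finitely many periodic points, then it has at least
$n+1$ fixed points. Consequently every Hamiltonian diffeomorphism of $M$ has at least
$n+1$ periodic points.
\end{thm}

\begin{thm}\label{rigid}
Let $M=S^2(a_1)\times\dots\times S^2(a_n)$ with arbitrary areas, and let
$\psi\in\Ham(M,\omega)$ be settled. Then for all $k\ge1$,
$$\gamma(\psi^{2k})\le 4(a_1+\dots+a_n)\,\delta_k .$$
Consequently $\liminf_k\gamma(\phi^k)=0$ for every $\phi\in\Ham(M,\omega)$ with
finitely many periodic points.
\end{thm}

\begin{rem}
By Theorem \ref{main}, on these manifolds every map with at most $n$ fixed points has
infinitely many periodic points. We do not settle the question for general closed
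symplectic manifolds, since Lemma \ref{z} below is special to products of spheres. For
$n\ge3$ spheres with incommensurable areas we obtain Theorem \ref{rigid}, but only
three fixed points in place of $n+1$.
\end{rem}

Section 2 recalls the filtered Floer theory that we need and carries out the
computations in quantum cohomology. Section 3 determines when an isolated fixed point
has a nonzero local square. The two theorems are proved in \S4.

\section{The filtered Floer complexes and the quantum Steenrod square}

\subsection{The filtered complexes}

Let $M$ be a product of spheres or a quadric, and let $\F$ be a field. Denote by
$\Lambda$ the Novikov field of series $\sum c_jT^{\lambda_j}$ with $c_j\in\F$ and real
$\lambda_j\to+\infty$, and by $\val$ the least exponent. Fix a homomorphism
$\rho:H_2(M;\Z)\to\F^\times$, and count curves of class $B$ with the weight
$\rho(B)T^{\omega(B)}$. This defines the quantum product $*$ on
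$QH=H^*(M;\F)\otimes\Lambda$. Put $\langle a,b\rangle=\int_Ma*b$, and
$\nu_0(\sum\lambda_je_j)=\min\val\lambda_j$ for a basis $e_j$ of $H^*(M;\F)$.

Let $\psi$ be settled. Choose a Hamiltonian isotopy from the identity to $\psi$, and a
capping of the orbit of each fixed point $x$. For $k\in\Z\setminus\{0\}$ let $x^k$ be
the $k$-th iterate of this capped orbit and $HF(x^k)$ its local Floer cohomology over
$\F$. We use the conventions of \cite{BSWX}: the differential increases the action,
the degree is $n$ plus the Conley--Zehnder index, and a minimum of a $C^2$-small
function has degree $0$. Put
$$C_k=\bigoplus_{x\in\Fix\psi}HF(x^k)\otimes\Lambda .$$
If the $e_j$ are taken from bases of the local groups, the action
$\A(\sum\lambda_je_j)$ is the minimum over $j$ of $\val\lambda_j$ plus the action of
the orbit of $e_j$. The terms at which the minimum is attained form the \emph{leading
term}. We also put $C_0=QH$, with $\A=\nu_0$ and zero differential. A map is
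\emph{filtered} if it does not decrease $\A$. Its \emph{leading part} consists of the
terms that preserve $\A$.

We use the following known facts.

\smallskip
\noindent(F1) For $k\ne0$, $C_k$ has a differential $d$ that strictly increases $\A$,
and there is the PSS isomorphism $\Phi:QH\to H(C_k)$. The spectral invariant $\nu_k(a)$
is the largest action of a cocycle representing $\Phi(a)$. If $0\ne a\in H^j(M;\F)$,
then $\nu_k(a)$ is the action of a recapping of some $x^k$ whose local cohomology is
nonzero in degree $j$.

\smallskip
\noindent(F2) There are filtered products $C_k\otimes C_l\to C_{k+l}$ that correspond
to $*$ under $\Phi$. They are associative and unital on the cohomology of the
subcomplexes $\{\A\ge c\}$. In particular
$\nu_{k+l}(a*b)\ge\nu_k(a)+\nu_l(b)$. For $k,l>0$ the leading part is the direct sum of
the local products $HF(x^k)\otimes HF(x^l)\to HF(x^{k+l})$, which add degrees. If
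$k\neq0$, $a\ne0$ and $b\in H^{>0}(M;\F)$, then $\nu_k(b*a)>\nu_k(a)$.

\smallskip
\noindent(F3) For $b\ne0$,
$\nu_{-k}(b)=\min_{a\ne0}\bigl(\val\langle a,b\rangle-\nu_k(a)\bigr)$.

\smallskip
\noindent(F4) Suppose that $\psi=\phi^m$ and that the isotopy is an $m$-th iterate.
Rotation of loops by $1/m$ gives a filtered automorphism of $C_1$ that induces the
identity on cohomology. Its leading part maps the summand of $x$ isomorphically onto
the summand of $\phi(x)$.

\smallskip
The complex $C_k$ has an orthogonal basis consisting of cocycles and of elements
$\eta_j$ whose coboundaries $d\eta_j$ are distinct basis elements \cite{UZ}. The numbers
$\A(d\eta_j)-\A(\eta_j)>0$ are the \emph{bar lengths}. Let $\beta_k$ be their sum. In
the remaining three facts $\F$ has characteristic $2$, and $h$ is a variable of degree
one.

\smallskip
\noindent(F5) $\beta_{2k}\ge2\beta_k$.

\smallskip
\noindent(F6) The module $C_{2k}[[h]]$ has an $h$-linear differential, and there is an
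isomorphism $\Phi^{eq}:QH[[h]]\to H(C_{2k}[[h]])$. At $h=0$ they reduce to $d$ and
$\Phi$. If a cocycle $\xi\in C_k$ represents $\Phi(a)$, then $\Phi^{eq}(\QSt(a))$ is
represented by a cocycle all of whose coefficients have action at least $2\A(\xi)$.
Here $\QSt:QH\to QH[[h]]$ is the quantum Steenrod square. It is additive, and
$\QSt(\lambda a)=\lambda^2\QSt(a)$ for $\lambda\in\Lambda$.

\smallskip
\noindent(F7) The local square $HF(x^k)\to HF(x^{2k})$ is the reduction at $h=0$ of an
injective map $HF(x^k)\to HF_{\Z/2}(x^{2k})$ that doubles degrees.

\smallskip
For monotone manifolds, (F1) and (F2) are in \cite{PSS,GG1,Sh1}, (F3) is in \cite{EP},
(F4) is in \cite{PS}, and (F5)--(F7) are in \cite{Se,W2,ShZ,Sh1,Sh2}. A product of
spheres of unequal areas is not monotone, and there we use the extension of this
theory to all closed symplectic manifolds \cite{BX2,BSWX}. The twist $\rho$ requires no
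new moduli spaces, since all the maps are defined one homology class at a time. Note
for (F5) that doubling an orbit replaces the weight $\rho(B)T^{\omega(B)}$ by its
square. So, as in the untwisted case, the Tate complex of $C_{2k}$ comes from $C_k$ by
extending scalars along the Frobenius map of $\Lambda$, which doubles all bar lengths.

Put $\gamma_k=-\nu_k(1)-\nu_{-k}(1)$. For $\F=\F_2$ and $\rho=1$ we have
$\gamma(\psi^k)\le\gamma_k$ by the definition of the spectral norm. The next inequality
is due to Kislev and Shelukhin \cite{KS}.

\begin{lem}\label{bars}
Every bar length of $C_k$ is at most $\gamma_k$.
\end{lem}

\begin{proof}
Let $\zeta$ be a coboundary of action $c$, and let $e_\pm\in C_{\pm k}$ represent
$\Phi(1)$ with action $\nu_{\pm k}(1)$. The product $\zeta e_-$ is a coboundary in
$C_0$, hence zero, while $e_-e_+=1$. By associativity $\zeta$ is a coboundary in the
subcomplex $\{\A\ge c-\gamma_k\}$.
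\end{proof}

\subsection{Products of spheres in characteristic two}

Let $M=\prod_{i=1}^nS^2(a_i)$ and $A=a_1+\dots+a_n$. Let $l_i\in H_2(M;\Z)$ be the
classes of the factors and $x_i\in H^2(M;\F)$ the dual classes. For
$I\subset\{1,\dots,n\}$ put $x_I=\prod_{i\in I}x_i$ and $a_I=\sum_{i\in I}a_i$. Here the
cup and quantum products agree. The point class is $\mu=x_1\cdots x_n$, and
$$QH=\Lambda[x_1,\dots,x_n]\big/\bigl(x_i^2-\rho(l_i)T^{a_i}\bigr).$$
We make two choices of coefficients, one in each of the next two lemmas.

\begin{lem}\label{field}
If $\F=\F_2(t_1,\dots,t_n)$ and $\rho(l_i)=t_i$, then $\gamma_k\le A$ for all $k$.
\end{lem}

\begin{proof}
We follow the argument of \cite{EP}. Sending $x_i$ to $\sqrt{t_i}\,T^{a_i/2}$
identifies $QH$ with the Novikov field over $\F_2(\sqrt{t_1},\dots,\sqrt{t_n})$. The
elements $\prod_{i\in I}\sqrt{t_i}$ are independent over $\F$, so the valuation of this
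field is
$$v\Bigl(\sum\lambda_Ix_I\Bigr)=\min_I\,(\val\lambda_I+a_I/2).$$
Hence $\nu_0(a)\ge v(a)-A/2$ and $v(a)\le\val\langle a,1\rangle+A/2$. By (F3) choose
$a$ with $\nu_{-k}(1)=\val\langle a,1\rangle-\nu_k(a)$. Then
$$\nu_k(1)\ge\nu_k(a)+\nu_0(a^{-1})\ge\nu_k(a)-v(a)-A/2\ge-\nu_{-k}(1)-A.\qedhere$$
\end{proof}

\begin{lem}\label{z}
Let $\F=\F_2$ and $\rho=1$. Let $\varepsilon:QH\to\Lambda$ be the algebra homomorphism
with $\varepsilon(x_i)=T^{a_i/2}$, and put $z=\prod_{i=1}^n(x_i+T^{a_i/2})$. Then for
all $a\in QH$,
$$a*a=\varepsilon(a)^2\cdot1,\qquad\langle a,z\rangle=\varepsilon(a),\qquad
\QSt(z)=h^{2n}\mu .$$
\end{lem}

\begin{proof}
The elements $y_i=x_i+T^{a_i/2}$ have square zero and generate $\ker\varepsilon$. Since
squaring is additive, the first formula follows. Also $a*z=\varepsilon(a)z$ and
$\int_Mz=1$, which gives the second.

On a single sphere $\QSt(1)=1$ and $\QSt(x_i)=h^2x_i+T^{a_i}$ \cite{W1}. On $M$ we use
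the product complex structure. It is compatible with every choice of areas, and all its
genus zero stable maps are regular, so the counts defining $\QSt$ in a given homology
class do not depend on the areas. A parametrized sphere in $M$ is an $n$-tuple of
parametrized spheres in the factors, and the K\"unneth formula for $\QSt$ \cite{BSWX}
gives, class by class,
$$\QSt(x_I)=\prod_{i\in I}(h^2x_i+T^{a_i}).$$
Expanding $z$ and using additivity and semilinearity, we get
$\QSt(z)=\prod_i(h^2x_i+T^{a_i}+T^{a_i})=h^{2n}\mu$.
\end{proof}

\section{The local squares of isolated fixed points}

Local Floer cohomology and its product depend, up to an even shift of degree, only on
the germs of the time-one maps. They are unchanged along deformations in which the
fixed points stay uniformly isolated, and they satisfy the K\"unneth formula for split
germs. The following normal form is implicit in \cite{GG2}.

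\begin{lem}\label{normal}
Let $f$ be a germ of a symplectomorphism of $\R^{2n}$ with an isolated fixed point at
$0$, and suppose that $-1$ is not an eigenvalue of $df(0)$. Let $V_0=\R^{2m}$ be the
generalized eigenspace of $1$, and $L$ the restriction of $df(0)$ to its symplectic
complement $V_1$. Then there is a path of germs $f_s$ from $f$ to $g\times L$ such that
$0$ is a uniformly isolated fixed point of both $f_s$ and $f_s^2$. Here $g$ is the
time-one map of an autonomous Hamiltonian $F$ on $V_0$ that has an isolated critical
point at $0$, with Hessian as small as we please.
\end{lem}

\begin{proof}
For a compact family of germs without the eigenvalue $-1$ we have
$$f_s^2(w)-w=\bigl(I+df_s(0)+o(1)\bigr)\bigl(f_s(w)-w\bigr)\quad\text{as }w\to0,$$
uniformly in $s$. So it suffices to keep $0$ uniformly isolated for $f_s$.

A germ without the eigenvalue $-1$ has a generating function $S$, defined by
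$f(w)-w=X_S\bigl((w+f(w))/2\bigr)$. Its critical points are the fixed points. The
Hessian of $S$ at $0$ splits along $V_0\oplus V_1$ and is nondegenerate on $V_1$. By
the splitting lemma there is a local diffeomorphism $\kappa$, with $d\kappa(0)=I$, such
that $S\circ\kappa$ is a function on $V_0$ plus a quadratic form on $V_1$. The
functions $S\circ((1-s)\,\mathrm{id}+s\kappa)$ have the same Hessian and a uniformly
isolated critical point. They generate a path from $f$ to $g_0\times L$, with $dg_0(0)$
unipotent.

A unipotent symplectic matrix has symplectic conjugates arbitrarily close to $I$.
Conjugating along a path, we may assume that the generating function $F$ of $g_0$ has
small Hessian near $0$. Let $F'$ be the generating function of the time-one map $g$ of
$F$. Along a trajectory of duration one, $X_F$ varies by $O(\|D^2F\|\,|X_F|)$. Hence
$|\nabla F'-\nabla F|\le\frac12|\nabla F|$ near $0$, and the functions $(1-s)F+sF'$
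generate the rest of the path.
\end{proof}

Let $x$ be a fixed point of a settled $\psi$, with mean index $\Delta(x)$. Let $2m$,
$2e$ and $2r$ be the numbers of eigenvalues of $d\psi(x)$ that are equal to $1$, that
lie elsewhere on the unit circle, and that lie off it. Thus $m+e+r=n$. We recall the
behaviour of $HF(x^k)$ under iteration.

\begin{prop}[\cite{GG2,SZ}]\label{iter}
One can write the $2e$ eigenvalues as $\exp(\pm2\pi i\theta_j)$, $1\le j\le e$, in such
a way that the following holds. Put
$$D_k(x)=r+2\sum_{j=1}^e\{k\theta_j\},$$
where $\{\cdot\}$ is the fractional part. There is a graded vector space $W_x$,
supported in degrees $0,\dots,2m$, such that for all $k\ge1$,
\begin{equation}\label{degree}
HF^{\,i+k\Delta(x)+D_k(x)}(x^k)\cong W_x^i .
\end{equation}
The space $W_x$ is the local Morse cohomology of an isolated critical point in
$\R^{2m}$. If $W_x^0\ne0$, or $W_x^{2m}\ne0$, then that point is a local minimum,
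respectively maximum, and $\dim W_x=1$.
\end{prop}

\begin{prop}\label{square}
Let $\F$ have characteristic $2$ and let $k\ge1$. The product
$HF(x^k)\otimes HF(x^k)\to HF(x^{2k})$ is nonzero if and only if
\begin{equation}\label{cond}
W_x=W_x^0\cong\F,\qquad r=0,\qquad \{k\theta_j\}<1/2\ \text{ for all }j.
\end{equation}
\end{prop}

\begin{proof}
We prove it in two steps.

\smallskip
\noindent\emph{Step 1.} Suppose that $W_x=W_x^0\cong\F$. Let $\xi$ and $\xi'$ generate
$HF(x^k)$ and $HF(x^{2k})$. By \eqref{degree},
$$2\deg\xi-\deg\xi'=2D_k(x)-D_{2k}(x)=r+2\,\#\{j:\{k\theta_j\}>1/2\}.$$
If $\xi^2\ne0$, this number is zero, and \eqref{cond} follows because the $\theta_j$ are
irrational. Conversely, suppose that it is zero. Since $HF(x^{2k})$ is one-dimensional,
$HF_{\Z/2}(x^{2k})=\F[[h]]\,\xi'$. By (F7) the image of $\xi$ in this group is a nonzero
element of degree $\deg\xi'$. It therefore survives at $h=0$, and $\xi^2\ne0$.

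\smallskip
\noindent\emph{Step 2.} It remains to show that the product vanishes if $W_x^0=0$. Then
$m>0$. Apply Lemma \ref{normal} to $\psi^k$. By the K\"unneth formula it suffices to
show that the local product $HF(F)\otimes HF(F)\to HF(2F)$ is zero, where
$HF(F)\cong W_x$ lies in positive degrees. By deformation invariance we may replace this
product with
$$HF(\sigma\lambda F)\otimes HF(\sigma F)\to HF(\sigma(1+\lambda)F)$$
for any $\sigma,\lambda\in(0,1]$.

Normalize $F(0)=0$. Extend $F$ to the torus $T^{2m}$ so that, for some $\eta>0$, the
point $0$ is the only critical point with value in $[-\eta,\eta]$. Choose a ball $B$
about $0$ on which $F<\eta$. Choose a function $G\ge F$, with $\eta$ as a regular value,
such that
$$G=F\text{ near }0,\qquad G>-\eta/4\text{ everywhere},\qquad G>\eta\text{ outside }B.$$
Fix $\lambda\le1/2$ so small that each function $F+\lambda((1-s)F+sG)$, $0\le s\le1$,
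has $0$ as its only critical point with value in $[-\eta/2,\eta/2]$. Then take $\sigma$
very small.

Write $K^{[a,b)}(f)$ for the Floer cohomology of $\sigma f$ on the torus in the action
window $[\sigma a,\sigma b)$. For $C^2$-small autonomous Hamiltonians Floer theory is
Morse theory \cite{SZ}. So $K^{[a,b)}(f)=H^*(\{f<b\},\{f<a\})$, and the continuation
maps for $f\le f'$ are the restrictions. Put
$$I_1=[-\lambda\eta/4,\lambda\eta),\qquad I_2=[-\lambda\eta/4,\eta),\qquad
I_3=[-\lambda\eta,\lambda\eta/2).$$
Products and continuation maps form a commutative diagram
$$\begin{CD}
K^{I_1}(\lambda F)\otimes K^{I_2}(F)@>>>K^{I_3}(F+\lambda F)\\
@VVV@VVV\\
K^{I_1}(\lambda G)\otimes K^{I_2}(F)@>>>K^{I_3}(F+\lambda G).
\end{CD}$$
Indeed, the natural target window is $[-\lambda\eta/2,3\lambda\eta/4)$. Lowering it to
$I_3$ absorbs the error of order $\sigma^2$ in the action that comes from the Poisson
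bracket of $\sigma F$ and $\sigma\lambda G$.

Each window in the top row contains only the critical point $0$, so that row is the
local product. The right vertical map is an isomorphism by the choice of $\lambda$. On
the first factor, the left vertical map is the restriction
$$H^*(\{F<\eta\},\{F<-\eta/4\})\to H^*(\{G<\eta\}).$$
It factors through $H^*(B)$, because $\{G<\eta\}\subset B\subset\{F<\eta\}$. Its source
lies in positive degrees, so it is zero. Hence the top row is zero.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{rigid}}

\subsection{Proof of Theorem \ref{rigid}}

We keep the notation of \S2.2 and proceed in four steps.

\smallskip
\noindent\emph{Step 1.} We first show that the Floer differential vanishes.

\begin{prop}\label{perfect}
For every field of characteristic $2$, every $\rho$ and every $k$, we have
$\dim C_k=2^n$, and the differentials of $C_k$ and $C_{2k}[[h]]$ are zero.
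\end{prop}

\begin{proof}
By Proposition \ref{iter}, $\dim C_k$ is the same for all $k\ge1$. It depends neither
on $\rho$ nor on the choice of a field of characteristic $2$. So we may compute it with
the coefficients of Lemma \ref{field}. Each $C_k$ has $b=(\dim C_1-2^n)/2$ bars. By
(F5) and Lemmas \ref{bars} and \ref{field},
$$2^j\beta_1\le\beta_{2^j}\le bA\quad\text{for all }j.$$
Thus $\beta_1=0$ and $b=0$. For $k<0$ apply this to $\psi^{-1}$. Finally, each of the two
complexes is free of the same rank as its cohomology, so its differential is zero.
\end{proof}

For the rest of \S4.1 we take $\F=\F_2$ and $\rho=1$. By Proposition \ref{perfect},
$\Phi$ and $\Phi^{eq}$ take values in the complexes themselves, and
$\nu_k(a)=\A(\Phi(a))$.

\smallskip
\noindent\emph{Step 2.} Next we find a class that is squared with no gain of action.

\begin{prop}\label{exact}
For every $k\ne0$ there is a class $a\in QH$ with $a*a=1$ and
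\begin{equation}\label{eq}
\nu_{2k}(1)=2\nu_k(a)=-\nu_{-2k}(\mu).
\end{equation}
\end{prop}

\begin{proof}
By (F3), after multiplying by a scalar, there is an $a$ with $\langle a,z\rangle=1$ and
$\nu_k(a)=-\nu_{-k}(z)$. Lemma \ref{z} gives $a*a=1$, so
$$\nu_{2k}(1)\ge2\nu_k(a).$$
Now apply (F6) to $\Phi(z)\in C_{-k}$. By Lemma \ref{z}, all coefficients of
$h^{2n}\Phi^{eq}(\mu)$ have action at least $2\nu_{-k}(z)$. The coefficient of $h^{2n}$
is $\Phi(\mu)$. Therefore
$$\nu_{-2k}(\mu)\ge2\nu_{-k}(z)=-2\nu_k(a).$$
On the other hand, (F3) gives
$\nu_{2k}(1)+\nu_{-2k}(\mu)\le\val\langle1,\mu\rangle=0$. So both displayed inequalities
are equalities.
\end{proof}

Since $\mu*\mu=T^A$, (F2) gives $\nu_{2k}(1)+A\ge\nu_{2k}(\mu)$. Using \eqref{eq} with
$-k$ in place of $k$, we obtain
\begin{equation}\label{width}
\gamma_{2k}=\nu_{2k}(\mu)-\nu_{2k}(1)\le A\qquad(k\ne0).
\end{equation}

\smallskip
\noindent\emph{Step 3.} When $\delta_k$ is small the squaring can be repeated.

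\begin{prop}\label{double}
If $k\ge1$, $J\ge1$ and $\delta_k<2^{-J}$, then $\nu_{2^Jk}(1)=2^{J-1}\nu_{2k}(1)$.
\end{prop}

\begin{proof}
Take $a$ from Proposition \ref{exact}. Write the leading term of $\Phi(a)\in C_k$ as
$\sum_x\xi_x$, where $\xi_x$ is an element of $HF(x^k)$ times a power of $T$. The square
of $\Phi(a)$ is $\Phi(1)\in C_{2k}$, and by \eqref{eq} its action is exactly
$2\A(\Phi(a))$. By (F2), the set $X=\{x:\xi_x^2\ne0\}$ is therefore nonempty, and the
leading term of $\Phi(1)\in C_{2k}$ is $\sum_{x\in X}\xi_x^2$.

Each $x\in X$ satisfies \eqref{cond}. Its angles have $\{k\theta_j\}<1/2$ and
$\operatorname{dist}(k\theta_j,\Z)<2^{-J}$, so $\{k\theta_j\}<2^{-J}$. Hence \eqref{cond}
also holds with $2^ik$ in place of $k$, for $0\le i\le J-1$. The local groups of $x$ are
one-dimensional, so by Proposition \ref{square} the repeated squares $\xi_x^{2^i}$ are
nonzero for $1\le i\le J$.

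The element $\Phi(1)\in C_{2^{i+1}k}$ is the square of $\Phi(1)\in C_{2^ik}$. By
induction, the leading term of $\Phi(1)\in C_{2^ik}$ is $\sum_{x\in X}\xi_x^{2^i}$ for
$1\le i\le J$. Its action is $2^i\nu_k(a)$.
\end{proof}

\smallskip
\noindent\emph{Step 4.} The map $\psi^{-1}$ is settled and has the same numbers
$\delta_k$. Apply Proposition \ref{double} to $\psi$ and to $\psi^{-1}$, and add. With
\eqref{width} this gives
$$2^{J-1}\gamma_{2k}=\gamma_{2^Jk}\le A\qquad\text{whenever }\delta_k<2^{-J}.$$
Every $\theta$ in \eqref{delta} is an integer or irrational, so $\delta_k<1/2$. If
$\delta_k>0$, choose $J\ge1$ with $2^{-J-1}\le\delta_k<2^{-J}$. If $\delta_k=0$, let
$J\to\infty$. In either case
\begin{equation}\label{final}
\gamma(\psi^{2k})\le\gamma_{2k}\le4A\,\delta_k .
\end{equation}
The last assertion of Theorem \ref{rigid} follows by passing to a settled iterate.
\hfill$\Box$

\subsection{Proof of Theorem \ref{main}}

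Let $\psi$ be a settled iterate of $\phi$, generated by the iterated isotopy. Take
$\rho=1$, with $\F=\F_2$ in cases (a) and (b) and $\F=\Q$ in case (c). Call
$x\in\Fix\psi$ \emph{essential} if $W_x\ne0$.

The differential of $C_1$ vanishes. In cases (a) and (b) this is Proposition
\ref{perfect}. In case (c) it follows from Shelukhin's theorem \cite{Sh1}: on a monotone
manifold with semisimple even quantum cohomology, such as the quadric over $\Q$, a map
with $\dim C_1>\dim H^*(M;\F)$ has infinitely many periodic points. Hence the
automorphism in (F4) is the identity, and every essential point is fixed by $\phi$. It
remains to find $n+1$ essential points.

\smallskip
\noindent\emph{Case (a).} The periods of $\omega$ form a group $\tau\Z$ with $\tau>0$.
Choose $k$ with $4A\delta_k<\tau$. By (F2),
$$\nu_{2k}(1)<\nu_{2k}(x_1)<\nu_{2k}(x_1x_2)<\dots<\nu_{2k}(\mu).$$
By \eqref{width} and \eqref{final}, the first and last of these $n+1$ numbers differ by
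less than $\tau$. So they are distinct modulo $\tau$. By (F1) each is the action of an
essential point with some capping, and a change of capping changes the action by a
multiple of $\tau$. Thus there are $n+1$ essential points.

\smallskip
\noindent\emph{Case (b).} The argument applies to any product of $n\ge2$ spheres. The
first paragraph of the proof of Proposition \ref{double} does not use the hypothesis on
$\delta_k$. With $k=1$ it gives a fixed point $x$ satisfying \eqref{cond}. Its local
cohomology is one-dimensional, and its degree exceeds the mean index by $D_1(x)<n$.
Likewise there is such a point $x'$ for $\psi^{-1}$.

Reversing time changes the signs of the Conley--Zehnder index and of the mean index. So
at a point with one-dimensional local cohomology, the excesses for $\psi$ and for
$\psi^{-1}$ add up to $2n$. Hence $x\ne x'$. These two points contribute $2$ to
$\dim C_1=2^n\ge4$, so there is a third essential point.

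\smallskip
\noindent\emph{Case (c).} The minimal Chern number is $n$, so $C_k$ is graded modulo
$2n$. Choose $k\ge1$ with $\operatorname{dist}(k\Delta(x),2n\Z)<1/2$ for all fixed
points $x$.

Suppose that $HF(x^k)$ is nonzero in a degree divisible by $2n$, and write this degree
as $i+k\Delta(x)+D_k(x)$ according to \eqref{degree}. Then $i+D_k(x)$ is within $1/2$ of
$2n\Z$. Since $0\le i\le2m$ and $0\le D_k(x)\le2(n-m)$, we get $i=0$ or $i=2m$. By
Proposition \ref{iter}, $HF(x^k)$ is one-dimensional. The part of $QH$ of degree
divisible by $2n$ is spanned by the unit and the point class. So there are at least two
essential points whose local cohomology lies entirely in degrees divisible by $2n$.

Let $u$ be the hyperplane class and $\tau$ the area of a line. The relation
$u^{*(n+1)}=4T^\tau u$ \cite{Be} and (F2) give
$$\nu_k(u)<\nu_k(u^{*2})<\dots<\nu_k(u^{*(n+1)})=\nu_k(u)+\tau .$$
For $1\le j\le n-1$ the class $u^{*j}$ lies in $H^{2j}(M;\Q)$, and the numbers
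$\nu_k(u^{*j})$ are distinct modulo $\tau$. By (F1) they belong to $n-1$ distinct
essential points. These have local cohomology in the degrees $2j\not\equiv0$ modulo $2n$,
so they differ from the two points found above. This gives $n+1$ essential points and
completes the proof of Theorem \ref{main}.\hfill$\Box$

\end{document}
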